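\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\dist}{dist}

\begin{document}
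\title{The Discrete Polynomial Carleson Operator along the Paraboloid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discrete Carleson--Radon operator
\[
\sup_{\deg P\le d}\ \sup_{r\ge1}\Big|\sum_{0<|t|\le r}
f(x'-t,\,x_{k+1}-|t|^2)\,e^{2\pi iP(t)}K(t)\Big|
\]
is bounded on $\ell^2(\Z^{k+1})$ for every $k\ge2$, every degree $d$ and
every Calder\'on--Zygmund kernel $K$. The supremum runs over all real
polynomials, including those with linear terms and multiples of $|t|^2$.
This settles the lattice form of the problem of Pierce and Yung in $\ell^2$.
The proof uses major arc rigidity to pass from phases on individual
paraboloids to a single phase on $\Z^{k+1}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Write $e(u)=e^{2\pi iu}$. Carleson's theorem \cite{Ca} is equivalent to the
$\ell^2(\Z)$ boundedness of
\[
\sup_{\xi\in\R}\Big|\sum_{t\ne0}f(x-t)\frac{e(\xi t)}{t}\Big|.
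\]
One may replace the phase $\xi t$ by a polynomial, or the shift $t$ by a
polynomial mapping. Either change brings in arithmetic, as is already seen in
the uniform bound of Arkhipov and Oskolkov \cite{AO} for
$\sum e(P(t))/t$. Here we make both changes.

Let $\cP_d$ be the space of real polynomials on $\R^k$ of degree at most $d$.
Let $K\in C^1(\R^k\setminus\{0\})$ satisfy
\begin{equation}\label{CZ}
|t|^k|K(t)|+|t|^{k+1}|\nabla K(t)|\le1,\qquad
\sup_{0<r<r'}\Big|\int_{r<|t|<r'}K\Big|\le1 .
\end{equation}
With $\gamma(t)=(t,|t|^2)$ and $x=(x',x_{k+1})\in\Z^k\times\Z$, define
\begin{equation}\label{C}
\mathbf C_df(x)=\sup_{P\in\cP_d}\ \sup_{r\ge1}
\Big|\sum_{t\in\Z^k,\ 0<|t|\le r}f(x-\gamma(t))\,e(P(t))K(t)\Big|.
\end{equation}

\subsection{The Continuous Carleson--Radon Transform}
For singular integrals on $\R^k$, Stein and Wainger \cite{SW} bounded the
supremum over polynomial phases without linear terms. Lie \cite{Li} and
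Zorin-Kranich \cite{ZK} removed this restriction. The integral analogue of
\eqref{C} was introduced by Pierce and Yung.

\begin{theorem}[Pierce and Yung \cite{PY}]
Let $k\ge2$. For $2\le j\le d$, fix a real homogeneous polynomial $p_j$ of
degree $j$, where $p_2$ is not a nonzero multiple of $|t|^2$. Then the
singular integral along $\gamma$, maximally modulated by the span of
$p_2,\dots,p_d$, is bounded on $L^p(\R^{k+1})$ for $1<p<\infty$.
\end{theorem}

The excluded phases are called \emph{resonant}, since they give the operator
modulation symmetries. The problem is to allow them; see
\cite[Open Problem 1]{Be1} and \cite[Section 1.2]{HL1}. Further classes of
phases and surfaces are treated in \cite{AMPY,BGH,HL1,Zh,Zhu}. The resonant
case of degree one was studied by Becker \cite{Be2} and, in all dimensions,
by Hsu and Lie \cite{HL2}.

\subsection{The Discrete Problem}
Without modulations, the $\ell^p$ theory of discrete singular Radon transforms
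is due to Ionescu and Wainger \cite{IW}. Without the Radon structure, the work
of Krause and Roos \cite{KR} led to the following result.

\begin{theorem}[Krause \cite{Kr}]
The discrete singular integral on $\Z^k$, maximally truncated and maximally
modulated by the polynomials in $\cP_d$ without linear terms, is bounded on
$\ell^p(\Z^k)$ for $1<p<\infty$.
\end{theorem}

Linear modulations of the Hilbert transform along the primes were recently
treated in \cite{FKMS}. We know of no earlier bound for \eqref{C} that allows
resonant phases.

\subsection{Statement of Main Theorem}
\begin{main}
Let $k\ge2$ and $d\ge1$, and let $K$ satisfy \eqref{CZ}. There is a constant
$C_{k,d}$, depending only on $k$ and $d$, such that
\[
\|\mathbf C_df\|_{\ell^2(\Z^{k+1})}\le C_{k,d}\|f\|_{\ell^2(\Z^{k+1})}.
\]
\end{main}

\begin{remark}
By Calder\'on transference, the same inequality holds in $L^2$ for any $k+1$
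commuting invertible measure-preserving transformations. The conditions
\eqref{CZ} are dilation invariant, so passing to Riemann sums also gives the
continuous $L^2$ estimate for all phases in $\cP_d$.
\end{remark}

\begin{remark}
We do not treat $k=1$ or $p\ne2$. The assumption $k\ge2$ is needed only for
\eqref{spread}. The restriction to $\ell^2$ comes from the quasi-polynomial
gain in Proposition \ref{single}.
\end{remark}

\subsection{Organization}
Section \ref{over} explains the method and its sources. Section \ref{pre}
collects the preliminary estimates. In Section \ref{rig} we prove major arc
rigidity for paraboloids, and in Section \ref{sing} we deduce an estimate at
one scale. Section \ref{dens} decomposes the operator by density. Sections
\ref{tree} and \ref{forest} sum over the scales, first for one polynomial and
then for many. Section \ref{end} completes the proof, and Section \ref{ppl}
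proves the preliminary lemmas.

\section{Overview of the Method and Main Idea}\label{over}
The change of variables $z(x)=(x',x_{k+1}+|x'|^2)$ is a bijection of
$\Z^{k+1}$ that turns paraboloids into hyperplanes:
\begin{equation}\label{straight}
z(x-\gamma(t))=z(x)-(t,\,2x'\cdot t).
\end{equation}
Let $\cQ_D$ be the space of polynomials $\widetilde Q\circ z$ with
$\deg\widetilde Q\le D$, and put $\cQ=\cQ_d$. These spaces are translation
invariant. The \emph{slice} of $Q$ at $x$ is
\[
Q^x(t)=Q(x-\gamma(t)).
\]
By \eqref{straight}, $Q^x\in\cP_d$ when $Q\in\cQ$. Hence
$\mathbf C_d(fe(Q))=\mathbf C_df$ for every $Q\in\cQ$.

\subsection{Difficulties in the Resonant Case}
Let $P_x$ be the phase selected at the point $x$.

\smallskip\noindent\textbf{Obstacle (i). There is no decay on the minor arcs.}
If $f=e(Q)$ and $P_x=-Q^x$, all oscillation disappears, whatever the
Diophantine nature of $P_x$. Decay can occur only when $P_x$ is far from the
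slices of each single polynomial.

\smallskip\noindent\textbf{Obstacle (ii). Gauss sums persist across scales.}
Even after a polynomial has been removed, the same Gauss sums occur at
unboundedly many scales, and they depend on $x$. A gain at each scale
therefore cannot simply be summed.

\subsection{The Central Idea: Major Arc Rigidity}
In their work on multi-parameter exponential sums, Kim and Song
\cite[Sections 2.3 and 5.3]{KS} showed that if many slices of a phase lie on
major arcs, then the phase itself lies on a coarser major arc. Their proof
inverts a Vandermonde matrix. The same principle is central in \cite{HKLMSW}.
We apply it to the slices $Q^x$:
\[
Q^x\text{ is on a major arc for many }x\in I
\quad\Longrightarrow\quad Q\text{ is on a major arc over }I.
\]
We use this three times. It lowers the step of the nilsequence supplied by the
inverse theorem for the Gowers norms. It then lowers the degree of the
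resulting polynomial to $d$. These two uses overcome Obstacle (i). Finally, it
shows that a few polynomials describe $P_x$ at all scales of a given density.
For Obstacle (ii), we regard the Gauss sums as a matrix-valued Carleson
measure, whose embedding constant is only logarithmic in the dimension.

The density decomposition and the separation of trees follow Fefferman
\cite{Fe}. The use of dual functions comes from Peluse and Prendiville
\cite{PP}, and step reduction comes from \cite{Le,LSS}. Replacing Gauss sums by
short averages is a device of \cite{IW}, also used in \cite{KS}. The random
selection in Section \ref{forest} is modelled on the isolation argument of
\cite{VV}.

\section{Preliminaries}\label{pre}
\noindent\textbf{Notation.}
We may assume $d\ge2$. The constants $C,c>0$ and those in $\lesssim$ depend
only on $k$ and $d$, and may change from line to line. Put
$|x|_*=\max(|x'|_\infty,|x_{k+1}|^{1/2})$. Distances in $\Z^{k+1}$ and
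$\T^{k+1}$ refer to this metric, and $\cM$ is the corresponding
Hardy--Littlewood maximal operator. For $s\ge0$, let $\cD_s$ be the set of
dyadic boxes in $\Z^{k+1}$ with sides $2^s,\dots,2^s,4^s$. We write $s(I)$ for
the scale of a box $I$ and $I^\sharp$ for its $2^{s(I)}$-neighborhood. The box
of $\cD_s$ containing $x$ is $I_s(x)$, and $\E_s$ is the averaging operator
over these boxes. The weight of a multi-index $\beta$ is
$\langle\beta\rangle=\beta_1+\dots+\beta_k+2\beta_{k+1}$.

A \emph{bump of scale $s$} is a function $\kappa(t)=2^{-sk}\kappa_0(2^{-s}t)$,
where $\kappa_0$ is supported in the unit ball and
$\|\kappa_0\|_{C^1}\lesssim1$. Set
\[
A^P[\kappa]f(x)=\sum_tf(x-\gamma(t))e(P(t))\kappa(t),\qquad
m^P[\kappa](\xi)=\sum_te(P(t)-\xi\cdot\gamma(t))\kappa(t).
\]
Thus $m^P[\kappa]$ is the multiplier of $A^P[\kappa]$, and
\begin{equation}\label{mod}
A^P[\kappa]f(x)=A^{P-Q^x}[\kappa](fe(Q))(x).
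\end{equation}

\smallskip\noindent\textbf{Basic Reduction.}
Let $\psi\ge0$ be smooth and radial, supported in $|t|\le1$ and equal to $1$ on
$|t|\le1/2$. Put $\psi_s=\psi(2^{-s}\cdot)$, $\phi_s=\psi_s/\int\psi_s$ and
$c_s=\int K(\psi_s-\psi_0)=O(1)$. Then
\[
K_s=K(\psi_s-\psi_{s-1})-c_s\phi_s+c_{s-1}\phi_{s-1},\qquad s\ge1,
\]
is a bump of scale $s$ with $\int K_s=0$. Write $A_s^P=A^P[K_s]$ and
$\cM_\gamma f=\sup_{s\ge0}A^0[\phi_s]|f|$. By telescoping,
\[
\mathbf C_df\le\sup_{P,b}\Big|\sum_{1\le s\le b}A_s^Pf\Big|+C\cM_\gamma f .
\]
By Mirek, Stein and Trojan \cite{MST}, both $\cM_\gamma$ and the maximally
truncated discrete singular Radon transform are bounded on $\ell^p$ for
$1<p<\infty$. Hence so is
$\mathcal Rf=\sup_{a,b}|\sum_{a\le s\le b}A_s^0f|$.

\subsection{Heights and Weyl Sums}
For polynomials $B=\sum B_\alpha t^\alpha$ on $\R^k$ and $B'$ on $\R^{k+1}$,
put
\[
\|B\|_s=\sum_{\alpha\ne0}|B_\alpha|2^{s|\alpha|},\qquad
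\|B'\|_I=\max_{x\in I}\sum_{\beta\ne0}
\frac{|\partial^\beta B'(x)|}{\beta!}2^{s(I)\langle\beta\rangle}.
\]
\begin{definition}[Height]
The height $\hgt_s(P)$ is the least value of $q(1+\|B\|_s)$ over all
decompositions $P=R+B$ in which $q\ge1$ is an integer and $qR$ has integer
coefficients. The height $\hgt_I(Q)$ is defined in the same way with
$\|\cdot\|_I$.
\end{definition}
Small height means that the polynomial lies on a major arc. Constant terms
contribute only unimodular factors, and we discard them. Heights satisfy
$\hgt(P+P')\le\hgt(P)\hgt(P')$, increase with $s$ and with $I$, and are
$O(2^{Cs})$ at scale $s$. Taylor's formula gives
\begin{align}
\hgt_s(Q^x)&\lesssim\hgt_{I_s(x)}(Q),\label{slice}\\
\hgt_J(Q)&\lesssim2^{Cj}\hgt_I(Q)\quad\text{if }j\ge0,\ s(J)\le s(I)+j,\
\dist(J,I)\le2^{s(I)+j}.\label{doub}
\end{align}
Weyl's inequality (see \cite{GT} and its erratum), with summation by parts,
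says that for a bump $\kappa$ of scale $s$,
\begin{equation}\label{weyl}
\Big|\sum_te(P(t))\kappa(t)\Big|\lesssim\hgt_s(P)^{-c},\qquad
\Big|\sum_{x\in I}e(Q(x))\Big|\lesssim|I|\hgt_I(Q)^{-c}.
\end{equation}
For rational $R$ and $\theta$, let $S(R,\theta)$ be the mean value of the
periodic function $e(R(t)-\theta\cdot\gamma(t))$ on $\Z^k$. Suppose that
$P=R+B$ realizes $\hgt_s(P)\le L$, that $\theta$ has denominator $q$, and that
$\tau=2^s|\xi-\theta|_*$. Summing over residue classes gives
\begin{equation}\label{riem}
m^P[\kappa](\xi)=S(R,\theta)\int e\big(B(t)-(\xi-\theta)\cdot\gamma(t)\big)
\kappa(t)\,dt+O\big(Lq(1+\tau)^22^{-s}\big).
\end{equation}
This holds for every decomposition with $q_R(1+\|B\|_s)\le L$, where $q_R$ is
the denominator of $R$.

\subsection{Multi-Frequency Estimates}
Fix a large integer $C_1=C_1(k,d)$. Given an integer $w\ge1$, put $v=C_1w$. Let
$\Theta_w$ be the set of rational points of $\T^{k+1}$ with denominator at most
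$2^w$. Let $\Phi_{j,\theta}$ be the Fourier projection to
$\{|\xi-\theta|_*\le2^{-j}\}$. For $j\ge v$ and $\theta\in\Theta_w$ these sets
are disjoint. Geometric series show that
\begin{equation}\label{sieve}
\sum_{x\in I^\sharp}\Big|\sum_{\theta\in\Theta_w}a_\theta e(\theta\cdot x)\Big|^2
\lesssim|I|\,|a|^2\qquad\text{if }s(I)\ge v,
\end{equation}
where $|a|^2=\sum|a_\theta|^2$. The next two lemmas are proved in Section
\ref{ppl}.

\begin{lemma}[Embedding]\label{emb}
Let $X\subset\Z^{k+1}$. For $x\in X$, let $j(x)\ge2v$ and $|S_x(\theta)|\le1$.
Suppose that for every vector $a$ and every box $I$ with $s(I)\ge v$,
\begin{equation}\label{carl}
\sum_{x\in X\cap I,\ j(x)\le s(I)+v}
\Big|\sum_{\theta\in\Theta_w}S_x(\theta)a_\theta e(\theta\cdot x)\Big|^2
\le\eta^2|I|\,|a|^2 .
\end{equation}
Then
$\big\|\sum_\theta S_x(\theta)\Phi_{j(x),\theta}h(x)\big\|_{\ell^2(X)}
\lesssim(w\eta+2^{-w})\|h\|_2$.
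\end{lemma}

By \eqref{sieve}, this contains a form of Bourgain's lemma \cite{Bo}: for every
$\Theta\subset\Theta_w$,
\begin{equation}\label{bour}
\Big\|\sup_{j\ge2v}\Big|\sum_{\theta\in\Theta}\Phi_{j,\theta}h\Big|\Big\|_2
\lesssim w\|h\|_2 .
\end{equation}
Put $\Phi_j=\sum_{\theta\in\Theta_w}\Phi_{j,\theta}$. We also need a version
that is local in space. Fix a smooth function $\varphi\ge0$, positive at the
origin and supported in $|y|_*\le1$. Let $\varphi_j$ be
$\varphi(2^{-j}y',4^{-j}y_{k+1})$, normalized to have sum $1$ over $\Z^{k+1}$.
Set
\[
\Pi_{s,\theta}h(x)=\sum_ye(\theta\cdot y)\varphi_{s-w}(y)h(x-y),\qquad
\Pi_s=\sum_{\theta\in\Theta_w}\Pi_{s,\theta}.
\]

\begin{lemma}[Major Arc Approximation]\label{app}
Let $L\ge2$. Consider
\[
h\longmapsto\sup_{10v\le a\le b}\ \sup_{P\in\cP_d,\ \hgt_b(P)\le L}
\Big|\sum_{a\le s\le b}A_s^PZ_sh\Big|.
\]
Its norm on $\ell^2$ is $O(L^C2^{-cw})$ if $Z_s=1-\Phi_{s-w}$ or
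$Z_s=1-\Pi_s$. It is $O(L^C)$ if $Z_s=\Pi_{s,\theta}$ for a fixed
$\theta\in\Theta_w$.
\end{lemma}

\subsection{Nilsequences}
We use the terminology of \cite[Section 2]{Le}. All filtrations have degree
bounded in terms of $d$. For $M\ge10$, the symbol $M^\#$ denotes a quantity at
most $\exp((\log M)^C)$. A nilsequence $\Psi(g(\cdot)\Gamma)$ on $G/\Gamma$ has
\emph{size at most $M$} if the complexity of $G/\Gamma$ and the Lipschitz norm
of $\Psi$ are at most $M$, and $\dim G\le\log M$. If $G$ has step $r$, vertical
frequencies refer to the last nontrivial term $G_{(r)}$ of the lower central
series. The function $\Psi$ is within $1/M$ of a sum of $M^\#$ functions that
have a vertical frequency, with frequencies and Lipschitz norms at most $M^\#$
\cite[Appendix A]{Le}.

\begin{theorem}[Leng, Sah and Sawhney {\cite[Theorem 1.2]{LSS}}]\label{LSS}
Fix $m\ge2$. If $|f|\le1$ and $\|f\|_{U^m[n]}\ge1/M$, then
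$|\E_{y\in[n]}f(y)\overline{\chi(y)}|\ge1/M^\#$ for some nilsequence $\chi$ of
degree $m-1$ and size at most $M^\#$.
\end{theorem}

\begin{theorem}[Leng \cite{Le}]\label{Leng}
Let $\Psi(g(t)\Gamma)$ be an $r$-step nilsequence on $\Z^k$ of size at most
$M$, where $\Psi$ has a nonzero vertical frequency $\xi$ of size at most $M$.
Suppose that its average over $[n]^k$ has modulus at least $1/M$. Then either
$n\le M^\#$, or there are at most $\dim G$ horizontal characters $\eta_i$ of
size at most $M^\#$ such that $\|\eta_i\circ g\|_{C^\infty[n]^k}\le M^\#$ and
$\xi$ vanishes on every iterated commutator of $r$ elements of
$\bigcap_i\ker\eta_i$.
\end{theorem}

The following standard consequence of factorization is also proved in Section
\ref{ppl}.

\begin{lemma}[Step Reduction]\label{step}
Let $\chi=\Psi(g(\cdot)\Gamma)$ be a nilsequence on $\Z^{k+1}$ of size at most
$M$ and step $r\ge2$, with vertical frequency $\xi$. Let $\cB$ be a rectangular
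box. Suppose that at most $\log M$ horizontal characters $\eta_i$, of size at
most $M$, satisfy $\|\eta_i\circ g\|_{C^\infty(\cB)}\le M$. Suppose also that
$\xi$ vanishes on every iterated commutator of $r$ elements of
$\bigcap_i\ker\eta_i$. Then, on $\cB$, $\chi$ is within $1/M$ of a sum of
$M^\#$ nilsequences of size at most $M^\#$ and step at most $r-1$.
\end{lemma}

\section{Major Arc Rigidity}\label{rig}
In this section, constants may also depend on the degree $D$. The Vandermonde
argument of \cite{KS} produces a denominator that is a power of the scale. We
need a power of the density instead. We therefore choose the nodes in a small
box, and then enlarge that box. The one-variable form of the next lemma is
\cite[Lemma 4.5]{GT}.

\begin{lemma}\label{rec}
Let $I\in\cD_s$ have its corner at the origin, and let
$F=\sum F_\beta x^\beta$ have degree at most $D$. Suppose that
$\|F(x)\|_\T\le\eta$ on a set $X\subset I$ with $|X|\ge|I|/L$, where $L\ge2$.
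If $2^s\ge L^{C}$ and $\eta\le L^{-C}$ with $C$ large, then there is an integer
$1\le q\le L^{C}$ such that
\[
\|qF_\beta\|_\T\le L^C\eta\,2^{-s\langle\beta\rangle}
\qquad\text{for all }\beta.
\]
\end{lemma}

\begin{proof}
Let $2^{s_1}$ be comparable to a large multiple of $L$. By pigeonholing, there
are boxes $I=I_s\supset I_{s-1}\supset\dots\supset I_{s_1}$, with
$I_j\in\cD_j$, in each of which $X$ has density at least $1/L$. Every
polynomial $H$ of degree at most $D$ satisfies
\begin{equation}\label{remez}
\max_{I_j}|H|\le L^C\max_{X\cap I_j}|H|.
\end{equation}
In one variable, this is Lagrange interpolation at $D+1$ points of $X$ whose
mutual distances are at least $c/L$ times the length. The general case follows
by treating one variable at a time.

\emph{The coarse arc.} By \eqref{remez}, $X\cap I_{s_1}$ contains a set of
nodes whose Vandermonde matrix for degree $D$ is invertible. After we translate
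$I_{s_1}$ to the origin, its entries are integers of size at most $L^C$. The
absolute value $q$ of its determinant is therefore at most $L^C$. Let $Z$
interpolate the integers nearest to $F$ at the nodes. By Cramer's rule,
$qZ\in\Z[x]$, and $H=F-Z$ satisfies $|H|\le L^C\eta$ on $I_{s_1}$.

\emph{The fine arc.} Suppose that $|qH|<1/2$ on $I_j$. At a point of
$X\cap I_j$ we have $\|qH\|_\T=\|qF\|_\T\le q\eta$, and so $|H|\le\eta$ there.
By \eqref{remez}, $|H|\le L^C\eta$ on $I_j$. Since $H$ is a polynomial,
$|H|\le CL^C\eta<1/(2q)$ on $I_{j+1}$. By induction, $|H|\le L^C\eta$ on $I$,
which gives the stated bounds for the coefficients of $qH=qF-qZ$.
\end{proof}

\begin{proposition}[Major Arc Rigidity]\label{rigid}
Let $0\le d'\le D$, $Q\in\cQ_D$, $I\in\cD_s$ and $L\ge2$. Suppose that for at
least $|I|/L$ points $x\in I$ there is $P_x\in\cP_{d'}$ with
$\hgt_s(Q^x-P_x)\le L$. Then there is $Q'\in\cQ_{d'}$ with
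$\hgt_I(Q-Q')\le L^C$. In particular, $\hgt_I(Q)\le L^C$ if $d'=0$.
\end{proposition}

\begin{proof}
Translate the corner of $I$ to the origin. If $2^s\le L^C$, the conclusion is
trivial. Otherwise, write $Q^x(t)=\sum c_{\alpha\beta}t^\alpha x^\beta$. By
pigeonholing, there are $q_0\le L$ and at least $|I|/L^2$ points $x$ with
\[
\Big\|q_0\sum_\beta c_{\alpha\beta}x^\beta\Big\|_\T\le L2^{-s|\alpha|}
\qquad\text{for all }|\alpha|>d'.
\]
Lemma \ref{rec} gives $q\le L^C$ such that
\begin{equation}\label{coef}
\|qc_{\alpha\beta}\|_\T\le L^C2^{-s(|\alpha|+\langle\beta\rangle)}
\qquad\text{for all }|\alpha|>d'\text{ and all }\beta.
\end{equation}
Let $Q'$ be the part of $Q$ of degree at most $d'$ in the variables $z$.
Consider the linear map from the $z$-coefficients of $Q-Q'$ to
$(c_{\alpha\beta})_{|\alpha|>d'}$. It has an integer matrix, and it sends
coefficients of weight $m$ to those with $|\alpha|+\langle\beta\rangle=m$.

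This map is injective. Indeed, let $\widetilde Q_j\ne0$ be the top homogeneous
part of $Q-Q'$, so that $j>d'$. By \eqref{straight}, the part of $Q^x$ of
degree $j$ is $(-1)^j\widetilde Q_j(t,2x'\cdot t)$. This is not identically
zero, since the points $(t,2x'\cdot t)$ cover an open set.

Hence each coefficient of $Q-Q'$ of weight $m$ is a fixed rational combination
of the $c_{\alpha\beta}$ with $|\alpha|>d'$ and
$|\alpha|+\langle\beta\rangle=m$. By \eqref{coef}, it lies within
$L^C2^{-sm}$ of a rational number, and these rationals have a common
denominator $O(q)$. Since $z$ preserves weights, $\hgt_I(Q-Q')\le L^C$.
\end{proof}

\section{The Estimate at One Scale}\label{sing}
Throughout this section, $\kappa$ is a bump of scale $s$, $P_x\in\cP_d$, and
\[
Tf(x)=\one_X(x)\,A^{P_x}[\kappa]f(x).
\]

\begin{proposition}[Inverse Theorem]\label{inv}
Let $X\subset I\in\cD_s$ and $M\ge10$. Suppose that
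$\|T^*u\|_2^2\ge|I|/M$ for some $|u|\le1$. Then there is $Q\in\cQ$ such that
$\hgt_s(P_x-Q^x)\le M^\#$ for at least $|I|/M^\#$ points $x\in X$.
\end{proposition}

\begin{proof}
Translate the corner of $I$ to the origin. The hypothesis gives
$|X|\gtrsim|I|/M$, so we may take $Q=0$ if $2^s\le M^\#$. We therefore assume
that $2^s$ exceeds every quantity $M^\#$ that occurs below.

\smallskip\noindent\textbf{Step 1. A Gowers norm is large.}
Let $f=T^*u$ and $\tilde f=f\circ z^{-1}$. Then $|f|\lesssim1$, $f$ is
supported in $I^\sharp$, and $\sum_x|Tf(x)|\ge|I|/M$. For $x\in I$, the
function $F_x(t)=f(x-\gamma(t))$ is supported in $|t|_\infty\le2^{s+1}$.
Approximating $\kappa$ on this cube by a trigonometric polynomial, we find a
linear form $\lambda$ such that
\[
\sum_{x\in X}\Big|\sum_tF_x(t)e(P_x(t)+\lambda(t))\Big|\ge M^{-C}2^{sk}|I|.
\]
Let $\ell$ be an integer comparable to a large power of $M$. Let $\mathcal H$
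be the set of $h\in\Z^k$ with $2^s/(2\ell)\le h_i\le2^s/\ell$ for all $i$ and
$\gcd(h_1,h_2)=1$. Then $|\mathcal H|\gtrsim(2^s/\ell)^k$. For
$h\in\mathcal H$, replace $t$ by $t+jh$ and average over $j\in[\ell]$. The
phase is a polynomial of degree at most $d$ in $j$, so $d+1$ applications of
the Cauchy--Schwarz inequality remove it. With H\"older's inequality this gives
\[
\E_{h\in\mathcal H}\sum_{x\in I}\sum_t\ell^{-d-2}\sum_{j,\mathbf n}
\prod_{\omega\in\{0,1\}^{d+1}}\mathsf C^{|\omega|}
\big[F_x(t+(j+\omega\cdot\mathbf n)h)\one_{[\ell]}(j+\omega\cdot\mathbf n)\big]
\ge M^{-C}2^{sk}|I|.
\]
Here $\mathsf C$ is complex conjugation, $\mathbf n\in\Z^{d+1}$, and $C$ does
not depend on $\ell$. The sum over $j,\mathbf n$ is nonnegative, so we may let
$x_{k+1}$ run over $\Z$. For fixed $x'$, $j$ and $h$, the map
$(x_{k+1},t)\mapsto z(x-\gamma(t+jh))$ is then a bijection onto $\Z^{k+1}$.

The vectors $\mathbf n$ for which two of the numbers
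$n_\omega=\omega\cdot\mathbf n$ coincide contribute $O(2^{sk}|I|/\ell)$. By
\eqref{straight}, some $\mathbf n$ with distinct $n_\omega=O(\ell)$ therefore
satisfies
\begin{equation}\label{pattern}
\Big|\E_\zeta\sum_{y\in\Z^{k+1}}\prod_\omega
\mathsf C^{|\omega|}\tilde f(y-n_\omega\zeta)\Big|\ge M^{-C}|I|,
\qquad\zeta=(h,2x'\cdot h),
\end{equation}
where $h\in\mathcal H$ and $x'\in[0,2^s)^k$ are uniformly distributed. Given
$h$, $x'\cdot h$ and $x_3,\dots,x_k$, the pair $(x_1,x_2)$ is determined up to
multiples of $(h_2,-h_1)$. It thus takes $O(\ell)$ values, and so
\begin{equation}\label{spread}
\mathbb P(\zeta=\zeta_0)\lesssim\ell^{k+1}/|I|\qquad\text{for every }\zeta_0.
\end{equation}

Use base expansion to choose a linear map $\iota:\Z^{k+1}\to\Z$ that is
injective on a box containing all the points in \eqref{pattern}. Reduce modulo
a prime $p\le M^C|I|$ large enough to prevent wraparound. By \eqref{spread},
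\eqref{pattern} becomes a count over $(\Z/p\Z)^2$, of size at least $M^{-C}$,
with a bounded weight in $\zeta$. The forms $\zeta$ and $y-n_\omega\zeta$ are
pairwise non-proportional. The generalized von Neumann inequality \cite{GT2}
shows that the transferred function $\tilde f$ has $U^{2^{d+1}}$ norm at least
$M^{-C}$.

\smallskip\noindent\textbf{Step 2. Correlation along many slices.}
Apply Theorem \ref{LSS} and compose the resulting nilsequence with $\iota$. We
obtain a nilsequence $\chi=\Psi(g(\cdot)\Gamma)$ on $\Z^{k+1}$, of size at most
$M^\#$, with
\[
|\langle u,T(\chi\circ z)\rangle|=|\langle f,\chi\circ z\rangle|\ge|I|/M^\#.
\]
Expand $\kappa$ once more and pigeonhole. For at least $|I|/M^\#$ points
$x\in X$,
\begin{equation}\label{corr}
\big|\E_{|t|_\infty\le2^s}\ \chi(z(x-\gamma(t)))\,e(p_x(t))\big|\ge1/M^\#,
\end{equation}
where $p_x-P_x$ is a linear form of height at most $M^\#$.

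\smallskip\noindent\textbf{Step 3. Lowering the step by rigidity.}
We claim that \eqref{corr} yields $Q\in\cQ_D$, with $D=O(1)$, such that
\begin{equation}\label{goal}
\hgt_s(P_x-Q^x)\le M^\#\qquad\text{for at least }|I|/M^\#\text{ points }x\in X.
\end{equation}
We use induction on the step $r$ of $G$. By expanding $\Psi$ and pigeonholing,
we may assume that it has a vertical frequency $\xi$. If $r=1$, then $\chi$ is
a constant multiple of a polynomial phase, and \eqref{goal} follows from
\eqref{weyl}. If $r\ge2$ and $\xi=0$, we apply Lemma \ref{step} with no
characters and use the induction hypothesis.

Now let $r\ge2$ and $\xi\ne0$. By \eqref{straight},
$t\mapsto(g(z(x-\gamma(t))),p_x(t))$ is a polynomial sequence in $G\times\R$,
where $\R$ is placed in every term of the filtration up to degree $d$. Apply
Theorem \ref{Leng} to it for each $x$ in \eqref{corr}. There are only $M^\#$
possible lists of horizontal characters $(\eta_i,l_i)$, $l_i\in\Z$. One list
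therefore occurs for at least $|I|/M^\#$ points. For these points, with
$Q_i=\eta_i\circ g\circ z$,
\[
\hgt_s(Q_i^x+l_ip_x)\le M^\#\qquad\text{for every }i.
\]
If some $l_i\ne0$, then \eqref{goal} holds with $Q=-Q_i/l_i$.

Suppose that every $l_i$ is zero. Then many slices of each $Q_i$ are on major
arcs, and Proposition \ref{rigid} with $d'=0$ gives $\hgt_I(Q_i)\le M^\#$.
After multiplying $\eta_i$ by an integer at most $M^\#$, we get
$\|\eta_i\circ g\|_{C^\infty(\cB)}\le M^\#$ on a box $\cB$ that contains all
the points $z(x-\gamma(t))$ in \eqref{corr}. The kernels are unchanged. Lemma
\ref{step} and pigeonholing now give \eqref{corr} for a nilsequence of smaller
step. This proves the claim.

\smallskip\noindent\textbf{Step 4. Lowering the degree by rigidity.}
By \eqref{goal} and Proposition \ref{rigid} with $d'=d$, there is $Q'\in\cQ$
with $\hgt_I(Q-Q')\le M^\#$. By \eqref{slice}, we may replace $Q$ by $Q'$ in
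\eqref{goal}.
\end{proof}

From now on, $\delta_N$ denotes $\exp(-c(\log N)^c)$, where $c>0$ may decrease
from line to line.

\begin{proposition}[Gain at One Scale]\label{single}
Let $X\subset\Z^{k+1}$ and $N\ge2$. Suppose that for every $I\in\cD_s$ and
$Q\in\cQ$, at most $2^{k+2}|I|/N$ points $x\in X\cap I$ satisfy
$\hgt_s(P_x-Q^x)\le N$. Then $\|T\|_{\ell^2\to\ell^2}\lesssim\delta_N$.
\end{proposition}

\begin{proof}
The sets $I^\sharp$ have bounded overlap, so we may assume $X\subset I$.
Proposition \ref{inv} gives
$\|T^*u\|_2\lesssim\delta_N|I|^{1/2}\|u\|_\infty$. By the Riesz--Thorin
theorem, it suffices to prove
$\|T^*u\|_2\lesssim|I|^{1/2-1/p}\|u\|_p$ for some $p<2$.

We have $|T^*u|\lesssim A^0[\phi_{s+1}]^*|u|$. Split the multiplier of this
operator according to $2^l\le\hgt_s(\xi\cdot\gamma)<2^{l+1}$. By \eqref{weyl},
the $l$th piece has $\ell^2\to\ell^2$ norm $O(2^{-cl})$. Its support has
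measure $O(2^{Cl}/|I|)$, so its $\ell^1\to\ell^2$ norm is
$O(2^{Cl}|I|^{-1/2})$. Interpolate with $p$ close to $2$ and sum over $l$.
\end{proof}

\section{Decomposition by Density}\label{dens}
\begin{definition}[Sparse Configuration]
A \emph{configuration} consists of a finite set $X$ and, for each $x\in X$, a
polynomial $P_x\in\cP_d$ and a finite interval $\sigma(x)=[a(x),b(x)]$ of
positive integers. Its operator is
\[
Tf(x)=\one_X(x)\sum_{s\in\sigma(x)}A_s^{P_x}f(x).
\]
It is \emph{$N$-sparse} if, for every box $I$ and every $Q\in\cQ$, at most
$2^{k+2}|I|/N$ points $x\in X\cap I$ satisfy
\[
\hgt_s(P_x-Q^x)\le N\qquad\text{for some }s\in\sigma(x)\text{ with }s\le s(I).
\]
\end{definition}
Points with $\sigma(x)=\emptyset$ are deleted from $X$. Sparseness is preserved
when $X$ or the intervals are made smaller. At each fixed scale it implies the
hypothesis of Proposition \ref{single}.

Fix a finite set $E$, polynomials $P_x$ and intervals $[1,b_0(x)]$ for
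$x\in E$. Put
\[
E_N(I,Q)=\{x\in E\cap I:\hgt_{s(I)}(P_x-Q^x)\le N\},\qquad Q\in\cQ.
\]
Call $(I,Q)$ \emph{$N$-dense} if $|E_N(I,Q)|\ge|I|/N$. Call $(x,s)$
\emph{$N$-captured} if $\hgt_s(P_x-Q^x)\le N$ for some $N$-dense pair $(I,Q)$
with $I\supset I_s(x)$. This property persists when $s$ decreases or $N$
increases, and it holds for all large $N$.

Let $N$ run over the powers of two that are at least a large constant $N_0$,
itself a power of two. Let $\sigma_N(x)$ be the set of $s\in[1,b_0(x)]$ for
which $N$ is the least such number with $(x,s)$ $N$-captured. These sets are
intervals, and they partition $[1,b_0(x)]$.

\begin{lemma}\label{sparse}
For $N>N_0$, the configuration $(E,P_x,\sigma_N(x))$ is $N/2$-sparse.
\end{lemma}

\begin{proof}
Put $N'=N/2$ and fix $(I,Q)$. Let $x\in E\cap I$ satisfy
$\hgt_s(P_x-Q^x)\le N'$, where $s\in\sigma_N(x)$ and $s\le s(I)$. Since $(x,s)$
is not $N'$-captured, no pair $(J,Q)$ with $J\supset I_s(x)$ is $N'$-dense. The
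pair $(\{x\},Q)$ is $N'$-dense. So the largest box $J\ni x$ for which $(J,Q)$
is $N'$-dense has $s(J)<s$. Its parent $\widehat J$ satisfies
$x\in E_{N'}(\widehat J,Q)$, and this set has fewer than $2^{k+2}|J|/N'$
points. The boxes $J$ are disjoint and lie in $I$. Summing over them proves the
lemma.
\end{proof}

\noindent\textbf{Selection of Tops.}
Fix $N$, and go through the boxes in order of decreasing size. In each box $I$,
keep selecting $N$-dense pairs $(I,Q)$ as long as $E_N(I,Q)$ contains at least
$|I|/(2N)$ points that lie in none of the sets selected earlier. Call the
selected pairs $\fa=(I_\fa,Q_\fa)$ the \emph{tops of level $N$}. They satisfy
$\sum_\fa|I_\fa|\le2N|E|$. Therefore the function
\[
\mathcal N_N(x)=\#\{\fa:\dist(x,I_\fa)\le N2^{s(I_\fa)}\}
\]
has $\ell^1$ norm $O(N^{k+3}|E|)$. If $N_0$ is large, the set
\begin{equation}\label{Eprime}
E'=\{x\in E:\mathcal N_N(x)\le N^{k+5}\text{ for every }N\}
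\end{equation}
has at least $|E|/2$ points. Let $T_N$ be the operator of the configuration
$(E',P_x,\sigma_N(x))$.

\begin{lemma}[Few Polynomials Suffice]\label{few}
Let $x\in E'$, and let $b(x)=\max\sigma_N(x)$. There is a top $\fa=\fa(x)$ of
level $N$ with $I_{b(x)}(x)\subset I_\fa$ and
$\hgt_{b(x)}(P_x-Q_\fa^x)\le N^C$.
\end{lemma}

\begin{proof}
Let $(I,Q)$ capture $(x,b(x))$. By the selection rule, at least $|I|/(2N)$
points of $E_N(I,Q)$ lie in sets $E_N(I_\fa,Q_\fa)$ with $I_\fa\supset I$. By
\eqref{Eprime}, there are at most $N^{k+5}$ such tops. For one of them,
\[
\hgt_{s(I)}\big((Q-Q_\fa)^y\big)\le N^2
\]
at no fewer than $|I|/(2N^{k+6})$ points $y\in I$. Proposition \ref{rigid}
gives $\hgt_I(Q-Q_\fa)\le N^C$. Now apply \eqref{slice}.
\end{proof}

\noindent\textbf{Overlap.}
Let $\mu$ range over tops, or over pairs of tops, of level $N$, and let
$X_\mu\subset E'$. Suppose that each $x\in X_\mu$ has a scale $b(x)$ such that
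every top $\fa$ in $\mu$ satisfies $b(x)\le s(I_\fa)$ and
$\dist(x,I_\fa)\le(N-8)2^{s(I_\fa)}$. Put
\[
\Sigma_\mu=\bigcup_{x\in X_\mu}\{y:|y-x|_*\le4\cdot2^{b(x)}\}.
\]
Then
\begin{equation}\label{overlap}
\sum_\mu\one_{\Sigma_\mu}\le N^{2(k+5)}.
\end{equation}
Indeed, among all these balls that contain a given point, take a smallest one,
with center $x_0$. Every top that occurs is counted by $\mathcal N_N(x_0)$.

\begin{lemma}[Crude Bound]\label{crude}
For $p=3/2,2,3$ we have $\|T_N\|_{\ell^p\to\ell^p}\lesssim N^C$.
\end{lemma}

\begin{proof}
Let $X_\fa=\{x:\fa(x)=\fa\}$, and write $P_x-Q_\fa^x=R+B$ as in Lemma
\ref{few}. We have $\|B\|_s\le N^C2^{s-b(x)}$. After applying \eqref{mod}, we
may therefore delete $B$ at the cost of $O(N^C\cM_\gamma f(x))$. The periodic
function $e(R(t))$ is a combination of at most $N^C$ characters
$e(\nu\cdot t)$, where $\nu$ has denominator at most $N^C$. Each character can
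be absorbed into $f$. Thus
\[
|T_Nf|\lesssim N^C\cM_\gamma f+\sum_\nu\max_\fa
\mathcal R\big(fe(Q_\fa-\nu\cdot x')\one_{\Sigma_\fa}\big).
\]
Bound the maximum by the $\ell^p$ sum, and use \eqref{overlap}.
\end{proof}

\section{Summing over Scales: One Polynomial}\label{tree}
\begin{proposition}[Tree Estimate]\label{treeprop}
Let $L\ge N\ge2$, and let $T$ be the operator of an $N$-sparse configuration.
Suppose that a single $Q\in\cQ$ satisfies $\hgt_{b(x)}(P_x-Q^x)\le L$ for all
$x\in X$. Then
\[
\|T\|_{\ell^2\to\ell^2}\lesssim(\log L)^2\delta_N .
\]
\end{proposition}

\begin{proof}
By \eqref{mod} we may assume $Q=0$, since subtracting $Q^x$ from $P_x$
preserves sparseness. Let $w$ be a large multiple of $\log L$, and let
$v=C_1w$. We call an error \emph{negligible} if its norm is $O(1/L)$.

The scales below $10v$ contribute $O(w\delta_N)$ by Proposition \ref{single},
so we assume $a(x)\ge10v$. By Lemma \ref{app}, we may replace $A_s^{P_x}$ by
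$A_s^{P_x}\Phi_{s-w}$ with negligible error. Write $P_x=R_x+B_x$, where $R_x$
has denominator at most $L$ and $\|B_x\|_{b(x)}\le L$. Put
\[
\cS_jh(x)=\sum_{\theta\in\Theta_w}S(R_x,\theta)\Phi_{j,\theta}h(x),\qquad
\Delta_j=\Phi_j-\Phi_{j+1}.
\]

\begin{claim}[Gauss Sums Form a Carleson Measure]\label{gauss}
Let $X'\subset X$. For $x\in X'$, let $s(x)\in\sigma(x)$ and $j(x)\ge s(x)+v$.
Then $\|\cS_{j(x)}h(x)\|_{\ell^2(X')}\lesssim w\|h\|_2$. If moreover
$\|B_x\|_{s(x)}\le N^{1/2}$ on $X'$, then the factor $w$ can be replaced by
$w\delta_N$.
\end{claim}

\begin{proof}[Proof of Claim \ref{gauss}]
We verify \eqref{carl}. Its points form a set $Y\subset X'\cap I$ on which
$10v\le s(x)\le s(I)$. Let
$H=\one_{I^\sharp}\sum a_\theta e(\theta\cdot)$. By \eqref{riem}, for $x\in Y$,
\[
A^{R_x}[\phi_{s(I)}]H(x)=\sum_\theta S(R_x,\theta)a_\theta e(\theta\cdot x)
+O(2^{-v}|a|).
\]
The operator on the left is bounded on $\ell^2$, by the argument that ends the
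proof of Proposition \ref{single}, or directly by positivity. With
\eqref{sieve}, this gives \eqref{carl} with $\eta=O(1)$.

Assume now that $\|B_x\|_{s(x)}\le N^{1/2}$. If
$\hgt_{s(I)}(R_x-\widetilde Q^x)\le N^{1/2}/2$ for some
$\widetilde Q\in\cQ$, then $\hgt_{s(x)}(P_x-\widetilde Q^x)\le N$. By
sparseness, this happens for at most $2^{k+2}|I|/N$ points of $Y$. Proposition
\ref{single}, applied to the phases $R_x$ at scale $s(I)$, gives \eqref{carl}
with $\eta=O(\delta_N)$. In both cases the claim follows from Lemma \ref{emb}.
\end{proof}

\begin{claim}[One Scale at Each Point]\label{one}
For any choice of $s(x)\in\sigma(x)$,
\[
\|A_{s(x)}^{P_x}\Phi_{s(x)-w}f(x)\|_{\ell^2(X)}\lesssim w\delta_N\|f\|_2 .
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{one}]
Write $\Phi_{s-w}=\sum_{-w\le i<v}\Delta_{s+i}+\Phi_{s+v}$. For each $i$,
Proposition \ref{single} bounds the square of the norm of the corresponding
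term by $C\delta_N^2\sum_s\|\Delta_{s+i}f\|_2^2\le C\delta_N^2\|f\|_2^2$.

The function $U=e(-\theta\cdot)\Phi_{s+v,\theta}f$ has frequencies in
$|\xi|_*\le2^{-s-v}$. Hence $|U(x-y)-U(x)|\lesssim2^{-v}\cM U(x)$ for
$|y|_*\le2^s$. Together with \eqref{riem} at $\xi=\theta$, this gives
\[
A_s^{P_x}\Phi_{s+v}f(x)=\Big(\int e(B_x)K_s\Big)\cS_{s+v}f(x)
+O\Big(2^{-v}\sum_\theta\cM\big(\sup_{j\ge2v}|\Phi_{j,\theta}f|\big)(x)\Big).
\]
The error is negligible by \eqref{bour}. By van der Corput's lemma, the
integral is $O((1+\|B_x\|_s)^{-1/d})$. Apply the second part of Claim
\ref{gauss} where $\|B_x\|_{s(x)}\le N^{1/2}$, and the first part elsewhere.
\end{proof}

By Claim \ref{one}, the top $v$ scales and the bottom $v+w$ scales of
$\sigma(x)$ contribute $O(w^2\delta_N)$. Let $[a',b']=[a'(x),b'(x)]$ be the
remaining interval, and keep only the points at which it is nonempty. For
$s\le b'$ we have $\|B_x\|_s\le L2^{-v}2^{s-b'}$. Deleting $B_x$ therefore
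costs $O(L2^{-v}\cM_\gamma(\sup_{j\ge2v}|\Phi_jf|))$, which is negligible.

On the support of $\Phi_{s-w,\theta}$, define
$\lambda_s(\xi)=\int e(-(\xi-\theta)\cdot\gamma(t))K_s(t)\,dt$. By
\eqref{riem}, the multiplier of $A_s^R$ there equals
$S(R,\theta)\lambda_s(\xi)+O(2^{Cw-s})$. These errors remain negligible after
summing over $s\ge10v$ and over the $L^C$ possible $R$ modulo $\Z[t]$. For
$i\ge-w$, define $h_i$ by
\[
\widehat{h_i}=\sum_{s\ge10v}\lambda_s\,\widehat{\Delta_{s+i}f}.
\]
The summands have disjoint supports, and $\int K_s=0$. Hence
$\|h_i\|_2\lesssim\min(1,2^{-i})\|f\|_2$. The main term is exactly
\[
\sum_{i\ge-w}\big(\cS_{a'+i}h_i(x)-\cS_{b'+1+i}h_i(x)\big).
\]
Every index here is at least $a(x)+v$, and $\|B_x\|_{a(x)}\le1$. Claim
\ref{gauss} with $s(x)=a(x)$ bounds the norm of this sum by
$Cw\delta_N\sum_i\|h_i\|_2\lesssim w^2\delta_N\|f\|_2$.
\end{proof}

\section{Summing over Scales: Many Polynomials}\label{forest}
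\begin{proposition}\label{level}
For $N>N_0$ we have $\|T_N\|_{\ell^2\to\ell^2}\lesssim(\log N)^C\delta_N$.
\end{proposition}

Let $\fa(x)$ be as in Lemma \ref{few}, and let $L=N^C$ be the bound there.
Choose $w$ to be a large multiple of $\log N$, and then choose $W$ to be a
large multiple of $w$. By Lemma \ref{sparse} and Proposition \ref{single}, we
may discard the scales below $10v$.

\subsection{Isolating One Top}
Let $m=\lceil\log_2N^{k+5}\rceil+1$, so that $10m+10\le N$. For
$s\in\sigma_N(x)$ and $0\le i\le m$, let $\cB_i(x,s)$ be the set of tops $\fc$
of level $N$ such that
\[
s(I_\fc)\ge s,\qquad\dist(x,I_\fc)\le10i\,2^{s(I_\fc)},\qquad
\hgt_{I_s(x)}(Q_{\fa(x)}-Q_\fc)\le2^{iW}.
\]
These sets contain $\fa(x)$ and have at most $N^{k+5}$ elements. They increase
with $i$ and decrease with $s$. Each $\sigma_N(x)$ therefore splits into
$O(m^2)$ intervals on which all the integers $\lfloor\log_2|\cB_i|\rfloor$ are
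constant. On each interval, two consecutive ones of these $m+1$ integers are
equal. At the cost of a factor $O(m^4)$, we may thus pass to a configuration
$(X,P_x,[a(x),b(x)])$ for which, with fixed $i$ and $j$,
\[
|\cB_i(x,b(x))|\ge2^j,\qquad|\cB_{i+1}(x,a(x))|<2^{j+1}
\qquad\text{for all }x\in X.
\]

Mark each top independently with probability $2^{-j-2}$. Call $x$
\emph{isolated} if $\cB_{i+1}(x,a(x))$ contains exactly one marked top
$\fc(x)$, and this top lies in $\cB_i(x,b(x))$. The probability of this event
is at least $2^j2^{-j-2}(1-2^{j+1}2^{-j-2})=1/8$. By averaging over the marks,
it suffices to bound the operator $T$ restricted to the isolated points of one
marking. So assume that every $x\in X$ is isolated.

By \eqref{slice}, $\hgt_{b(x)}(P_x-Q_{\fc(x)}^x)\lesssim L2^{mW}$. The
logarithm of this bound is $O((\log N)^2)$. Proposition \ref{treeprop} gives
\begin{equation}\label{eachtree}
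\|\one_{\{\fc(x)=\fc\}}T\|_{\ell^2\to\ell^2}\lesssim(\log N)^4\delta_N
\qquad\text{for every }\fc.
\end{equation}

\begin{claim}[Separation]\label{sep}
Let $x,y\in X$ with $\fc(x)\ne\fc(y)$. Let $s\in\sigma(x)$ and
$s'\in\sigma(y)$, and suppose that $|x-y|_*\le10\cdot2^{\max(s,s')}$. Then
$Q_{\fa(x)}-Q_{\fa(y)}$ has height $\gtrsim2^W$ on both $I_s(x)$ and
$I_{s'}(y)$.
\end{claim}

\begin{proof}
Assume $s\le s'$, and put $\fc=\fc(y)$. This marked top meets the first two
conditions in the definition of $\cB_{i+1}(x,s)$, but it does not belong to
that set. Hence $\hgt_{I_s(x)}(Q_{\fa(x)}-Q_\fc)>2^{(i+1)W}$. On the other
hand, \eqref{doub} gives $\hgt_{I_s(x)}(Q_{\fa(y)}-Q_\fc)\lesssim2^{iW}$. This
proves the claim on $I_s(x)$, and \eqref{doub} transfers it to $I_{s'}(y)$.
\end{proof}

\subsection{Orthogonality of Separated Trees}
For $x\in X$ and $\fa=\fa(x)$, put
\[
\widetilde Tf(x)=\sum_{s\in\sigma(x)}A_s^{P_x-Q_\fa^x}\,\Pi_s(fe(Q_\fa))(x).
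\]
Both $Tf(x)$ and $\widetilde Tf(x)$ depend only on $f\one_{\Sigma_\fa}$. By
Lemma \ref{app} and \eqref{overlap}, $\|T-\widetilde T\|\lesssim1/N$ when $w$
is large enough. In particular, \eqref{eachtree} also holds for
$\widetilde T$.

Let $u\in\ell^2(X)$. For $\mu=(\fa,\fc)$, let
$X_\mu=\{x:\fa(x)=\fa,\ \fc(x)=\fc\}$ and $u_\mu=u\one_{X_\mu}$. By the
definition of $\Pi_s$,
\[
\widetilde T^*u_\mu=e(-Q_\fa)\sum_{\theta\in\Theta_w}e(\theta\cdot)V_{\mu,\theta},
\qquad
V_{\mu,\theta}(y)=\sum_{x\in X_\mu}\sum_{s\in\sigma(x)}u(x)k_{x,s,\theta}(y).
\]
The kernel $k_{x,s,\theta}$ vanishes outside $|y-x|_*\le2^{s+1}$. For
$|y-y'|_*\le2^s$ it satisfies
\begin{equation}\label{lip}
|k_{x,s,\theta}(y)-k_{x,s,\theta}(y')|\lesssim2^{Cw}2^{-s(k+3)}|y-y'|_* .
\end{equation}
The last part of Lemma \ref{app} gives
$\|V_{\mu,\theta}\|_2\lesssim L^C\|u_\mu\|_2$.

Fix $\mu=(\fa,\fc)$ and $\mu'=(\fa',\fc')$ with $\fc\ne\fc'$, and put
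$H=Q_\fa-Q_{\fa'}$. Suppose that some kernel of $\mu$ and some kernel of $\mu'$
have intersecting supports, since otherwise the two terms are orthogonal. By
Claim \ref{sep} and \eqref{doub}, $H$ has height $\gtrsim2^W$ on all large
boxes near a given point. Its height on a single point is $O(1)$. The maximal
boxes $J$ with $\hgt_J(H)\le2^{W/2}$ therefore partition $\Z^{k+1}$. They
satisfy $\hgt_J(H)\gtrsim2^{W/2}$, by \eqref{doub} applied to their parents.
Hence \eqref{weyl} gives, for $\theta,\theta'\in\Theta_w$,
\begin{equation}\label{osc}
\Big|\sum_{y\in J}e\big(-H(y)+(\theta-\theta')\cdot y\big)\Big|
\lesssim2^{Cw-cW}|J|.
\end{equation}

Only those $J$ matter that meet the intersection of the support of a kernel of
$\mu$ with the support of a kernel of $\mu'$. By Claim \ref{sep} and
\eqref{doub}, both of these kernels have scale at least $s(J)+cW$. In
particular, $J\subset\Sigma_\mu\cap\Sigma_{\mu'}$. Any other kernel of $\mu$
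whose support meets $J$ is close enough to the kernel of $\mu'$ for Claim
\ref{sep} to apply. So it also has scale at least $s(J)+cW$, and the same holds
with $\mu$ and $\mu'$ exchanged. Summing \eqref{lip} over these scales, we get
\[
|V_{\mu,\theta}(y)-V_{\mu,\theta}(y')|\lesssim2^{Cw-cW}\min_J\cM u_\mu,
\qquad y,y'\in J,
\]
and likewise for $\mu'$. Put
$G_\mu=\one_{\Sigma_\mu}\sum_\theta(|V_{\mu,\theta}|+\cM u_\mu)$. Replace the
two functions $V$ by their averages over $J$, and use \eqref{osc}. This yields
\[
|\langle\widetilde T^*u_\mu,\widetilde T^*u_{\mu'}\rangle|
\lesssim2^{Cw-cW}\sum_yG_\mu(y)G_{\mu'}(y).
\]
By \eqref{overlap}, the sum of these terms over all pairs with $\fc\ne\fc'$ is
at most
\[
C2^{Cw-cW}N^{2(k+5)}\sum_\mu\|G_\mu\|_2^2\lesssim N^{-2}\|u\|_2^2,
\]
provided that $W/w$ is large. By \eqref{eachtree}, the terms with $\fc=\fc'$
sum to $O((\log N)^8\delta_N^2\|u\|_2^2)$. This proves Proposition
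\ref{level}.\qed

\section{Proof of the Main Theorem}\label{end}
By the basic reduction and linearization, it suffices to bound, uniformly, the
operator $T$ of a configuration with intervals $[1,b_0(x)]$. Let $E$ be a
finite subset of its domain, let $F$ be finite, and suppose that
$|f|\le\one_F$ and $|u|\le\one_E$. Put $\rho=\max(|E|/|F|,|F|/|E|)$. With $E'$
as in \eqref{Eprime}, we have $\one_{E'}T=\sum_NT_N$. Lemma \ref{crude} and
Proposition \ref{level} give
\[
\frac{|\langle Tf,u\one_{E'}\rangle|}{|E|^{1/2}|F|^{1/2}}
\lesssim\sum_N\min\big((\log N)^C\delta_N,\ N^C\rho^{-1/6}\big)
\lesssim(\log2\rho)^{-2}.
\]
Here the level $N_0$ is covered by Lemma \ref{crude} alone.

Repeat the argument with $E\setminus E'$ in place of $E$, and continue. The
successive sets have at most $2^{-j}|E|$ points. While they have at least
$\rho^{-1/2}|E|$ points, the corresponding ratio is at least $\rho^{1/2}$. The
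later sets contribute $O(\rho^{-1/4}|E|^{1/2}|F|^{1/2})$ in total. Thus
\begin{equation}\label{restr}
|\langle Tf,u\rangle|\lesssim|E|^{1/2}|F|^{1/2}(\log2\rho)^{-2}.
\end{equation}
The same bound holds for every finite $E$, since we may enlarge the domain of
the configuration.

Now let $f$ and $u$ be finitely supported. By decreasing rearrangement, write
$f=\sum_if_i$, where $|f_i|\le a_i\one_{F_i}$, $|F_i|=2^i$ and
$\sum a_i^22^i\lesssim\|f\|_2^2$. Decompose $u$ in the same way, with numbers
$b_j$. By \eqref{restr} and Young's inequality,
\[
|\langle Tf,u\rangle|\lesssim\sum_{i,j}
\frac{a_i2^{i/2}\,b_j2^{j/2}}{(1+|i-j|)^2}\lesssim\|f\|_2\|u\|_2 .
\]
This proves the Main Theorem.\qed

\section{Proofs of Preliminary Lemmas}\label{ppl}
\subsection{The Embedding Lemma}
We use the matrix Carleson embedding theorem \cite{Ka,NPTV}. It states that if
$\Lambda_J$ are positive semidefinite $n\times n$ matrices with
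$\sum_{J\subset I}\Lambda_J\le\eta^2|I|\,\mathrm{Id}$ for all dyadic $I$, then
\begin{equation}\label{mce}
\sum_J\langle\Lambda_JU_J,U_J\rangle\lesssim\eta^2\log^2(n+1)\|U\|_2^2,
\end{equation}
where $U_J$ is the average of the vector-valued function $U$ over $J$. It is
stated there for intervals. It applies to our boxes because they form a
$2^{k+2}$-adic filtration.

\begin{proof}[Proof of Lemma \ref{emb}]
Let $U^j=(e(-\theta\cdot)\Phi_{j,\theta}h)_{\theta\in\Theta_w}$ and
$U=U^{2v}$. Then $\|U\|_2\le\|h\|_2$, and $U^j$ is the Fourier projection of
$U$ to $|\xi|_*\le2^{-j}$. We must estimate $\mathbf s_x\cdot U^{j(x)}(x)$,
where $\mathbf s_x=(S_x(\theta)e(\theta\cdot x))_\theta$. Write
\[
U^j=\E_jU+\E_{j-v}(U^j-\E_jU)+(1-\E_{j-v})U^j .
\]
For the first term, define $\Lambda_J$ by
$\langle\Lambda_Ja,a\rangle=\sum_{x\in X\cap J,\ j(x)=s(J)}|\mathbf s_x\cdot a|^2$.
Then \eqref{carl} and \eqref{mce} give the bound $Cw\eta\|U\|_2$.

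The second term is constant on the boxes of $\cD_{j-v}$. By \eqref{carl}, it
contributes at most $\eta(\sum_j\|U^j-\E_jU\|_2^2)^{1/2}$. This is
$O(\eta\|U\|_2)$ by a standard square function estimate (compare \cite{JSW}).
Indeed, the functions $Y_i=U^i-U^{i+1}$ are orthogonal, and they satisfy
\[
\|(1-\E_j)Y_i\|_2\lesssim2^{j-i}\|Y_i\|_2\quad(i\ge j),\qquad
\|\E_jY_i\|_2\lesssim2^{-c(j-i)}\|Y_i\|_2\quad(i<j).
\]
The first of these bounds also gives
$\sum_j\|(1-\E_{j-v})U^j\|_2^2\lesssim4^{-v}\|U\|_2^2$. Since
$|\mathbf s_x|^2\le|\Theta_w|\le2^{(k+2)w}$, the third term contributes
$O(2^{-w}\|U\|_2)$.
\end{proof}

\subsection{The Major Arc Approximation}
Let $\epsilon_0=1/(10C_1)$ and $s\ge10v$. An \emph{arc of scale $s$} is a set
of the form $\{\xi:\tau\le2^{\epsilon_0s}\}$, where $\tau=2^s|\xi-\theta|_*$
and $\theta$ has denominator $q\le2^{\epsilon_0s}$. The arcs of one scale are
disjoint. Call a sequence of multipliers $(m_s)$
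\emph{$\Lambda$-cancellative} if
\[
|m_s|\le\Lambda\big(2^{-cs}+q^{-c}\min(\tau,\tau^{-1})^c\big)\ \text{ on the arcs},
\qquad|m_s|\le\Lambda2^{-cs}\ \text{ elsewhere}.
\]

\begin{claim}\label{canc}
If $(m_s)$ is $\Lambda$-cancellative and $|m_s|\le\eta$, then
\[
\Big\|\sup_{a,b}\Big|\sum_{a\le s\le b}(m_s\hat h)^\vee\Big|\Big\|_2
\lesssim(\Lambda\eta)^{1/2}\|h\|_2 .
\]
\end{claim}

\begin{proof}
Take the geometric mean of the two bounds. It then suffices to prove the bound
$O(\Lambda)$, with a smaller $c$. The part of $m_s$ that is at most
$\Lambda2^{-cs}$ can be summed absolutely. Split the remaining part according
to $2^{l-1}<q\le2^l$ and $2^{-i-1}<\tau\le2^{-i}$. For fixed $l$ and $i$, the
pieces have disjoint supports as $s$ varies. Their sum, applied to $h$, is a
function $h_{l,i}$ with
$\|h_{l,i}\|_2\lesssim\Lambda2^{-c(l+|i|)}\|h\|_2$. Each partial sum over $s$
is a difference of two functions $\sum_\theta\Phi_{j,\theta}h_{l,i}$, and by
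the choice of $\epsilon_0$ we may take $j\ge2C_1(l+1)$. Apply \eqref{bour} with
parameter $l+1$, and sum over $l$ and $i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{app}]
Write $P=R+B$ with $B(0)=0$. There are at most $L^C$ choices of $R$ modulo
$\Z[t]$, so we fix one. We have
$\hgt_s(R-\xi\cdot\gamma)\ge\hgt_s(\xi\cdot\gamma)/L$. Moreover,
$\hgt_s(\xi\cdot\gamma)\ge\min(2^{\epsilon_0s},q\max(1,\tau))$ on an arc, and
$\hgt_s(\xi\cdot\gamma)>2^{\epsilon_0s}$ off the arcs. By \eqref{weyl} and
\eqref{riem}, the sequence $m^R[\kappa_s]$ is therefore $L^C$-cancellative
whenever the $\kappa_s$ are bumps of scale $s$ with integral zero.

Let $Z_s(\xi)$ denote the multiplier of $Z_s$. Its properties follow from the
separation of rationals and the bounds
$|1-\hat\varphi_j(\xi)|\lesssim2^j|\xi|_*$ and
$|\hat\varphi_j(\xi)|\lesssim(2^j|\xi|_*)^{-1}$. In all three cases,
\[
|Z_s|\lesssim1,\qquad|Z_s-Z_{s+1}|\lesssim\tau+2^{-cs}\quad\text{on the arcs}.
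\]
In the first two cases, we also have $|Z_s|\lesssim2^{-w/2}$ wherever
$\hgt_s(\xi\cdot\gamma)\le2^{w/2}$. Put $\eta=L^C2^{-cw}$ in these two cases,
and $\eta=1$ in the third. By \eqref{weyl}, $|m^R[\kappa]Z_s|\lesssim\eta$ for
every bump $\kappa$ of scale $s$.

Claim \ref{canc} now bounds the maximal partial sums of $A^R[\kappa_s]Z_sh$ by
$C(L^C\eta)^{1/2}\|h\|_2$, when the $\kappa_s$ have integral zero. This proves
the lemma for $B=0$.

The same bound holds for $\sup_s|A^R[\kappa_s]Z_sh|$ with arbitrary bumps. To
see this, subtract a multiple of $\phi_s$, so that only the case
$\kappa_s=\phi_s$ remains. The multipliers $n_s=m^R[\phi_s]Z_s$ are bounded and
tend to zero almost everywhere. Their differences are
\[
n_s-n_{s+1}=m^R[\phi_s-\phi_{s+1}]Z_s+m^R[\phi_{s+1}](Z_s-Z_{s+1}).
\]
These are $O(L^C)$-cancellative and $O(\eta)$. Write
$n_s=\sum_{j\ge s}(n_j-n_{j+1})$ and apply Claim \ref{canc} again.

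Finally, let $s\le b$, so that $\|B\|_s\le L2^{s-b}$. Multiplying by a smooth
cutoff and expanding in a Fourier series gives, on $|t|\le2^s$,
\[
e(B(t))-1=\sum_{\nu\in\Z^k}c_{\nu,s}\,e(\nu\cdot t/2^{s+2}),\qquad
|c_{\nu,s}|\lesssim L^C2^{s-b}(1+|\nu|)^{-k-2}.
\]
The function $K_s(t)e(\nu\cdot t/2^{s+2})$ is $1+|\nu|$ times a bump of scale
$s$. Apply the preceding supremum bound for each $\nu$, and sum over $\nu$ and
over $s\le b$.
\end{proof}

\subsection{Step Reduction}
\begin{proof}[Proof of Lemma \ref{step}]
Put $G'=\bigcap_i\ker\eta_i$. The factorization lemma \cite[Lemma A.1]{Le}
gives polynomial sequences with $g=\varepsilon g'\varrho$, where $\varepsilon$
is $M^\#$-smooth on $\cB$, $g'$ takes values in $G'$, and $\varrho$ is
$M^\#$-rational. The sequence $\varrho\Gamma$ is periodic, with a period
$q\le M^\#$.

Take a Lipschitz partition of unity on $\cB$ subordinate to $M^\#$ smaller
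boxes, and split further into residue classes modulo $q$. On the support of
each piece, $\varepsilon$ is close to a constant $\varepsilon_0$, and
$\varrho\Gamma=\varrho_0\Gamma$ for a rational element $\varrho_0$ of size at
most $M^\#$. If the boxes are small enough, $\chi$ differs there by at most
$1/M$ from $\Psi(\varepsilon_0g'(\cdot)\varrho_0\Gamma)$.

The function $y\mapsto\Psi(\varepsilon_0y\varrho_0\Gamma)$ is defined on
$G'/(G'\cap\varrho_0\Gamma\varrho_0^{-1})$. It is invariant under $G'_{(r)}$,
because this group is central in $G$ and $\xi$ vanishes on it. The function
therefore descends to a nilmanifold of the group $G'/G'_{(r)}$, which has step
at most $r-1$. By the bounds for rational subgroups and quotients in
\cite[Appendix B]{Le}, the new complexity and Lipschitz norm are at most
$M^\#$. Each cutoff is a Lipschitz function of a linear sequence on a torus of
bounded dimension. Since $r-1\ge1$, multiplying by it keeps the step at most
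$r-1$.
\end{proof}

\end{document}
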